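\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The initial value problem for $C^{1,1}$ geodesics]{The initial value problem for $C^{1,1}$ geodesics of K\"ahler metrics}
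\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^{1,1}$ geodesic starting at a smooth K\"ahler potential is determined by its initial velocity. No nondegeneracy is assumed, so this applies to every geodesic joining two K\"ahler metrics. More precisely, the Semmes--Donaldson description of geodesics as Hamiltonian flows in imaginary time holds almost everywhere. The main new ingredient is that an $\e$-geodesic, divided by $\e$, is a K\"ahler metric with locally bounded Ricci curvature. We also show that bounded geodesics can branch.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X^n,\omega)$ be a compact connected K\"ahler manifold, and let $\cH$ be the space of smooth functions $u$ with $\omega_u:=\omega+\ddbar u>0$. By work of Semmes \cite{Se} and Donaldson \cite{Don}, a path $u_t$ in $\cH$ is a geodesic for the Mabuchi metric \cite{Mab} exactly when
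\begin{equation}\label{hcma}
(\omega+\ddbar u)^{n+1}=0,
\end{equation}
where $u$ is viewed as a function of $x\in X$ and $\zeta=t+\ii y$ that does not depend on $y$.

The boundary value problem for \eqref{hcma} is well understood. Chen \cite{Ch} showed that any two points of $\cH$ are joined by a unique weak solution with bounded Laplacian, and Chu--Tosatti--Weinkove \cite{CTW1} showed that it is $C^{1,1}$. This is optimal \cite{LV,DL}. The same regularity holds for the rays attached to test configurations \cite{CTW2} and, by Chu--McCleerey \cite{CM}, on the smooth locus of a K\"ahler variety. Thus $C^{1,1}$ is the natural class in which to study the geometry of $\cH$.

Much less is known about the initial value problem. Semmes and Donaldson observed that a smooth geodesic is obtained by continuing the Hamiltonian flow of $\dot u_0$ to imaginary time. Rubinstein--Zelditch \cite{RZ} developed this for $C^3$ solutions with $\omega_{u_t}>0$. They proved that such solutions are determined by their initial data, and that for a dense set of data they do not exist. Their argument rests on the Monge--Amp\`ere foliation \cite{BK}. However, a geodesic between two points of $\cH$ need not be $C^2$, and its fiberwise forms can degenerate \cite{GS,XY}. Also, solutions of homogeneous Monge--Amp\`ere equations need not be foliated by discs \cite{RWN2,Du}. In his recent survey, Darvas \cite[Section 5]{Da} asks whether bounded geodesics are determined by their initial velocity, and points out that even the $C^{1,1}$ case is open. We settle both cases.

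\begin{theorem}\label{unique}
Let $u_t$ and $v_t$, $0\leq t\leq T$, be geodesics with $u_0=v_0\in\cH$ and $u_T,v_T\in C^{1,1}(X)$. If $\dot u_0=\dot v_0$, then $u_t=v_t$ for all $t$.
\end{theorem}

In particular, geodesics from a K\"ahler metric to other K\"ahler metrics never branch, and the ray of a test configuration is determined by its initial tangent. The proof shows how to recover the geodesic from its initial data.

\begin{theorem}\label{flow}
Let $u_t$, $0\leq t\leq1$, be a geodesic with $u_0\in\cH$ and $u_1\in C^{1,1}(X)$.
\begin{enumerate}[(a)]
\item The function $\dot u_0$ is semiconcave. Hence the vector field $\xi$ defined by $\iota_\xi\omega_{u_0}=\frac12d\dot u_0$ has bounded variation, and has a unique flow $\phi_y$ preserving $\omega_{u_0}^n$.
\item For almost every $x\in X$ there are $\ell>0$ and a continuous map $F_x:\{0\leq t<\ell,\ |y|<\ell\}\to X$, holomorphic for $t>0$, with
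\[
F_x(\ii y)=\phi_y(x).
\]
The map $F_x$ continues analytically along the whole interval $(0,1)$.
\item The maps $\Phi_t(x):=F_x(t)$ satisfy $(\Phi_t)_*\,\omega_{u_0}^n=\omega_{u_t}^n$ for $0\leq t<1$.
\end{enumerate}
\end{theorem}

For bounded geodesics the answer is negative, even if one of the two geodesics is $C^{1,1}$.

\begin{theorem}\label{branch}
On $\mathbb P^1$ with the Fubini--Study metric there are two distinct geodesic rays $u_t,v_t$ of bounded potentials, with $u_0=0$ and $u_t\in C^{1,1}$ for all $t$, such that $u_t=v_t$ for $0\leq t\leq\log4$.
\end{theorem}

The same example gives distinct model potentials of positive mass with the same contact set. This answers the second question in \cite[Section 5]{Da}.

The proof of Theorem \ref{flow} has two main ingredients. The first is a one-sided Hessian estimate at $t=0$, which places $\xi$ within the scope of Ambrosio's theory of flows \cite{Am}. The second is an observation about Chen's $\e$-geodesics. These define K\"ahler forms $\ti\omega$ on the total space, and we show that $\ti\omega/\e$ has locally bounded Ricci curvature and is non-collapsed at most points. Cheeger--Colding theory then produces holomorphic discs of a definite size, which take the place of the foliation. Rescaling a collapsing metric in this way is familiar from the study of Calabi--Yau fibrations \cite{GTZ}.

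\begin{remark}
We need a spatial $C^{1,1}$ estimate that does not use strict positivity of the boundary data. That such a refinement of He's estimate \cite{He} is possible was pointed out in the introduction of \cite{CM}, and we include a short proof. We treat only smooth $X$, and we do not know whether a bounded Laplacian is enough in Theorem \ref{unique}.
\end{remark}

Section \ref{background} fixes notation. Section \ref{estimates} contains the estimates for $\e$-geodesics, including our main technical result, Theorem \ref{main}. The three theorems above are proved in Section \ref{ivp}. The appendix contains the facts about K\"ahler manifolds with bounded Ricci curvature that we need.

\section{Background and Notation}\label{background}

We write $g$ for the metric of $\omega$, $D$ for its Levi-Civita connection, and $dm_0=\omega^n/\int_X\omega^n$. Let $\Sigma=\{\zeta=t+\ii y:0\leq t\leq1\}$. Forms on $X$ are pulled back to $X\times\Sigma$ without change of notation. The geodesic joining two bounded $\omega$-psh functions is the unique bounded, $y$-independent, $\omega$-psh solution of \eqref{hcma} with these boundary values. It is convex in $t$, so $\dot u_0$ is defined pointwise. The Monge--Amp\`ere energy $E$ is defined by $E(0)=0$ and $\frac d{dt}E(u_t)=\int_X\dot u_t\,\omega_{u_t}^n/\int_X\omega^n$. It is continuous under uniform convergence.

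A bounded function $h$ is semiconcave if $D^2h\leq Cg$ in the weak sense. Its gradient is then bounded and of bounded variation. A bounded family with a common constant $C$ is precompact in $C^0$ and in $W^{1,2}$. We use the following theorem of Ambrosio \cite{Am} (see also \cite{AC}), which follows from the Euclidean statement by working in charts.

\begin{theorem}\label{ambrosio}
Let $\xi$ be a bounded, divergence free vector field of bounded variation on $X$. Then $\xi$ has a measure preserving flow $\phi_y$, unique up to null sets. Suppose that $\mathbf Q$ is a finite measure on $C([-\ell,\ell],X)$ which is concentrated on integral curves of $\xi$, and whose marginals are all at most $dm_0$. Then $\gamma(y)=\phi_y(\gamma(0))$ for $\mathbf Q$-almost every $\gamma$ and all $y$.
\end{theorem}

From now on $u_t$ is as in Theorem \ref{flow}, and $h:=\dot u_0$. Replacing $\omega$ by $\omega_{u_0}$, we assume $u_0=0$. Constants $C$ and $c$ are positive and depend only on $(X,\omega)$ and $\|u_1\|_{C^{1,1}}$. A subscript $T$ indicates dependence on a number $T<1$ as well.

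Mollifying $u_1$ in charts, patching with a partition of unity and multiplying by $1-2\e^{1/n}$, we find $\vp_\e\in\cH$ with
\[
\vp_\e\to u_1\text{ uniformly},\qquad \|\vp_\e\|_{C^2}\leq C,\qquad \omega_{\vp_\e}^n\geq\e\omega^n .
\]
For $0<\e<2^{-n-1}$, let $U=U^\e$ be the smooth $y$-independent solution \cite{Ch} of
\begin{equation}\label{eps}
\begin{cases}
\ti\omega^{\,n+1}=(n+1)\e\,\omega^n\wedge\ii d\zeta\wedge d\ov\zeta,\qquad \ti\omega:=\omega+\ddbar U>0,\\
U_0=0,\qquad U_1=\vp_\e .
\end{cases}
\end{equation}
It is convex in $t$. For $K_0$ large, $-K_0t+2t^2$ and $\vp_\e-K_0(1-t)+2(1-t)^2$ are subsolutions, so
\begin{equation}\label{Udot}
|\dot U|\leq K_0 .
\end{equation}
The function $(1-s)u+2st^2$ with $s=\e^{1/(n+1)}$ is also a subsolution, after subtracting a small constant. Hence $U^\e\to u$ uniformly, by the comparison principle.

Let $\ti g$ be the metric of $\ti\omega$. Write $\omega_t$ for the restriction of $\ti\omega$ to a fiber $X\times\{\zeta\}$, write $g_t$ for its metric, and put
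\[
\mu:=\omega_t^n/\omega^n,\qquad dm_t:=\mu\,dm_0 .
\]
The lift of $\p_\zeta$ that is $\ti g$-orthogonal to the fibers is
\[
V=\p_\zeta+a,\qquad a=-\tfrac12g_t^{k\ov l}\dot U_{\ov l}\,\p_k .
\]
Equation \eqref{eps} says that $|V|^2_{\ti g}=\e/\mu$. Therefore
\begin{equation}\label{inverse}
\ti g^{-1}=g_t^{-1}+\frac\mu\e\,V\otimes\ov V .
\end{equation}
The horizontal lifts of $\p_t$ and $\p_y$ are $V_1=V+\ov V$ and $V_2=\ii(V-\ov V)$. Since $\ti\omega$ is closed, their flows preserve the forms $\omega_t$, and so the measures $dm_t$. Since $V_1\dot U=4\e/\mu$, we get
\begin{equation}\label{energy}
\int_X\dot U_t\,dm_t=\int_X\dot U_0\,dm_0+4\e t .
\end{equation}

Finally, the rescaled metric is
\[
G:=\ti g/\e ,
\]
and $\Delta$ denotes its complex Laplacian. We have $|d\zeta|_G^2=\mu$ and $|V|_G^2=1/\mu$. For $y$-independent functions, Stokes' theorem applied to $(f_1d^cf_2-f_2d^cf_1)\wedge\ti\omega^n$ gives
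\begin{equation}\label{green}
\int_X(f_1\Delta f_2-f_2\Delta f_1)\,dm_0=\frac14\frac d{dt}\int_X(f_1V_1f_2-f_2V_1f_1)\,dm_t .
\end{equation}
In particular $\int_X\Delta f\,dm_0=\frac14\frac{d^2}{dt^2}\int_Xf\,dm_t$.

\section{Estimates for $\e$-Geodesics}\label{estimates}

Our main technical result gives a function of finite energy along the horizontal directions that controls the size of holomorphic discs.

\begin{theorem}\label{main}
There are smooth, positive, $y$-independent functions $w=w^\e$ on $X\times\Sigma$, and a constant $c_1>0$, with the following properties.
\begin{enumerate}[(a)]
\item We have $w^2\leq\mu$ everywhere and $w\geq2c_1$ at $t=0$. Moreover
\[
\int_Xw^{-2}dm_t\leq C,\qquad\int_0^T\!\!\int_X|Vw|^2\,dm_t\,dt\leq C_T .
\]
\item For all $T<1$ and $\delta>0$ there is $r\in(0,1)$ for which the following holds. Suppose that $\e_j\to0$ and $P_j=(x_j,\zeta_j)\to(x_0,\zeta_0)$, with $0<t_0:=\mathrm{Re}\,\zeta_0\leq T$ and $w^{\e_j}(P_j)\geq\delta$. Then, along a subsequence, there are $r'>0$ and a holomorphic map $f:\{|\zeta-\zeta_0|<rt_0\}\to X$ with $|f'|_g\leq1/r$, such that
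\[
\sup\{d_g(x,f(\zeta)):(x,\zeta)\in B_G(P_j,r')\}\to0 .
\]
\end{enumerate}
\end{theorem}

We first bound the spatial Hessian, and improve the bound near $t=0$. Next we bound the Ricci curvature of $G$. We then compare the vector field $a$ at nearby points, which controls the volume of small balls along horizontal curves. The discs come from Lemma \ref{applem}.

Let $\nabla$ be the connection of the product metric $\widehat\omega=\omega+\ii d\zeta\wedge d\ov\zeta$. Indices $i,j,p,q$ run over all $n+1$ directions, and $k,l$ run over a unitary frame of $(X,g)$. Put $\cL=\ti g^{i\ov j}\nabla_i\nabla_{\ov j}$ and
\[
\Theta:=\tr_{\ti\omega}\widehat\omega=\tr_{\omega_t}\omega+\frac\mu\e(1+|a|_g^2),\qquad \cT:=\sum_k|\nabla_k\ti g|^2_{\ti g}.
\]
By \eqref{eps}, $\Theta\geq(n+1)\e^{-1/(n+1)}\geq2(n+1)$. So the barrier $b:=U+(K_0+3)t-2t^2$ satisfies
\begin{equation}\label{barrier}
t\leq b\leq Ct,\qquad\cL b=n+1-\Theta\leq-\Theta/2 .
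\end{equation}
Differentiating \eqref{eps} along complexified tangent vectors $e,e'$ of $X$ gives
\begin{equation}\label{diff}
\ti g^{i\ov j}\nabla^2_{e,e'}\ti g_{i\ov j}=\ti g^{i\ov q}\ti g^{p\ov j}\,\nabla_e\ti g_{p\ov q}\,\nabla_{e'}\ti g_{i\ov j}.
\end{equation}

\begin{lemma}\label{hessian}
We have $|DU|_g+|D^2U|_g\leq C$.
\end{lemma}

\begin{proof}
The argument is a variant of those in \cite{He,CTW1}.

\medskip\noindent{\bf Step 1.} The complex Hessian.

\medskip
Let $S=\tr_\omega\omega_t$. Commuting derivatives as in the Aubin--Yau estimate, and using \eqref{diff} and $S\Theta\geq1$, we get
\begin{equation}\label{AY}
\cL S\geq\cT-CS\Theta,\qquad|\p S|^2_{\ti g}\leq S\cT .
\end{equation}
The second inequality is Cauchy--Schwarz applied to $\p_iS=\sum_k\nabla_k\ti g_{i\ov k}$. Hence $\cL\log S\geq-C\Theta$. By \eqref{barrier}, $\log S-Ab$ has no interior maximum when $A$ is large. So $S\leq C$. Elliptic estimates on $X$ then give $|DU|_g\leq C$, and with \eqref{Udot} we obtain $|\p b|^2_{\ti g}\leq C\Theta$.

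\medskip\noindent{\bf Step 2.} The $(2,0)$-part.

\medskip
We claim that
\begin{equation}\label{commute}
\cL(D^2U)=\ti g^{i\ov j}D^2\ti g_{i\ov j}+O\big((1+|D^2U|)\Theta\big),
\end{equation}
and that the same holds with $\nabla_i$ and $\nabla_{\ov j}$ in the opposite order. If $i,j$ are both tangent to $X$, this is the Ricci identity on $X$. If both are the $\zeta$-direction, the derivatives commute. If exactly one is the $\zeta$-direction, the commutator is $O(|D\dot U|)=O(|a|)$. By \eqref{inverse} its coefficient is $O(\mu|a|/\e)$, so the product is $O(\Theta)$.

Let $\beta_{kl}=\nabla_k\nabla_lU$. Below, norms of derivatives of $\beta$ use $\ti g$ on the derivative index and $g$ on $k,l$. We have $\nabla_{\ov j}\beta_{kl}=\nabla_k\ti g_{l\ov j}+O(1)$, and so
\[
|\ov\nabla\beta|^2\leq C(\cT+\Theta).
\]
Where $|\beta|\geq1$, equations \eqref{diff} and \eqref{commute} give
\[
\cL|\beta|^2\geq|\nabla\beta|^2-2|\beta|\cT-C|\beta|^2\Theta .
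\]
Since $\p_i|\beta|^2=\langle\nabla_i\beta,\beta\rangle+\langle\beta,\nabla_{\ov i}\beta\rangle$, we also have
\[
|\beta|^2|\nabla\beta|^2\geq\big|\p|\beta|^2\big|_{\ti g}^2-2\big|\p|\beta|^2\big|_{\ti g}\,|\beta|\,|\ov\nabla\beta| .
\]
Combining these,
\[
\cL\log|\beta|^2\geq-\frac{2\cT}{|\beta|}-C\Theta-2\big|\p\log|\beta|^2\big|_{\ti g}\frac{|\ov\nabla\beta|}{|\beta|}.
\]
Consider $Q=\log|\beta|^2+S-Ab$ with $A\geq1$. Suppose it has an interior maximum at a point where $|\beta|\geq1$. There $\p Q=0$, so $|\p\log|\beta|^2|_{\ti g}\leq C\sqrt\cT+CA\sqrt\Theta$. Using \eqref{barrier} and \eqref{AY},
\[
0\geq\cL Q\geq\cT+\Big(\frac A2-C\Big)\Theta-\frac{CA}{|\beta|}(\cT+\Theta).
\]
Fixing $A$ large, we get $|\beta|\leq C$ at this point. As $\beta$ is bounded on the boundary, $Q\leq C$ everywhere.
\end{proof}

The next estimate is the source of the semiconcavity. A bound of this type for the Laplacian follows from the estimates of Darvas--Lu \cite{DLu}.

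\begin{proposition}\label{semiconcave}
We have $D^2U_t\leq Ctg$. Consequently
\begin{equation}\label{pinch}
\mu\leq1+Ct,\qquad\|\omega_t-\omega\|_{L^1}+\|\mu-1\|_{L^1}+\|\dot U_t-\dot U_0\|_{L^1}\leq Ct .
\end{equation}
The function $h$ is semiconcave, and $\dot U_0^\e\to h$ in $C^0\cap W^{1,2}$, with uniformly bounded gradients.
\end{proposition}

\begin{proof}
Let $\lambda$ be the largest eigenvalue of $D^2U$. For $A$ large, $\lambda-Ab\leq0$ on the boundary. Suppose that $\lambda-Ab$ has an interior maximum. Extend a unit eigenvector at that point to a local unit vector field $e$ on $X$, with $De=0$ at the point. Then $D^2U(e,e)-Ab$ has a local maximum there. The right side of \eqref{diff} is nonnegative for $e'=e$ real. So \eqref{commute} and Lemma \ref{hessian} give $\cL(D^2U(e,e))\geq-C\Theta$. This contradicts \eqref{barrier} if $A$ is large. Hence $\lambda\leq Ab\leq Ct$.

It follows that $\omega_t\leq(1+Ct)\omega$ and $\mu\leq1+Ct$. Since $\tr_\omega\omega_t$ and $\mu$ have averages $n$ and $1$, the first two $L^1$ bounds follow. For the third, $\dot U_t\geq\dot U_0$, and by \eqref{energy}
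\[
\int_X(\dot U_t-\dot U_0)\,dm_0=\int_X\dot U_t(1-\mu)\,dm_0+4\e t\leq Ct .
\]
The functions $U_t/t$ are uniformly bounded and uniformly semiconcave. The same is then true of their limits $\dot U_0$, $u_t/t$ and $h$. Finally $\dot U_0\leq U_t/t\leq\dot U_t$, so $\|U_t/t-\dot U_0\|_{L^1}\leq Ct$. Letting $\e\to0$ and then $t\to0$ shows that $\dot U_0^\e\to h$ in $L^1$. Compactness gives the stated convergence.
\end{proof}

We now turn to the metric $G$. Put
\[
\sigma:=\tr_G\,\omega=\mu|a|_g^2+\e\,\tr_{\omega_t}\omega .
\]
By \eqref{eps}, the Ricci form of $G$ is the pullback of $\Ric(\omega)$. Hence $|\Ric(G)|_G\leq C\sigma$. The Chern--Lu inequality \cite{Lu}, applied to the projections onto $X$ and $\Sigma$, gives
\begin{equation}\label{chernlu}
\Delta\log\sigma\geq-C\sigma,\qquad\Delta\log\mu\geq-C\sigma .
\end{equation}

\begin{proposition}\label{ricci}
We have $\sigma\leq C(1-t)^{-2}$. In particular $|\Ric(G)|_G\leq C_T$ for $t\leq T$.
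\end{proposition}

\begin{proof}
Consider $Q=\log\sigma-AU+2\log(1-t)$, which tends to $-\infty$ as $t\to1$. At $t=0$ we have $\sigma=|a|_g^2+n\e\leq C$, by Proposition \ref{semiconcave}. Since $\Delta U=(n+1)\e-\sigma$, at an interior maximum
\[
0\geq\Delta Q\geq(A-C)\sigma-A(n+1)\e-\frac{\mu}{2(1-t)^2}.
\]
Taking $A=C+1$ gives $\sigma(1-t)^2\leq C$ there. Hence $Q\leq C$.
\end{proof}

The following two-point estimate plays the role of the Sobolev bound in the commutator estimate of DiPerna--Lions \cite{DiL}.

\begin{lemma}\label{twopoint}
Fix a coordinate ball in $X$, and a smooth function $\chi\geq0$ with compact support in it. For $\e$ small and $v\in\C^n$ with $|v|\leq C\sqrt\e$,
\[
\int_0^T\!\!\int_X\chi(z)\,|a(z+v)-a(z)|^2\mu(z+v)\,dm_t(z)\,dt\leq C_T\,\e .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the sum of $U$ and a local potential for $\omega$, so that $\ddbar\Psi=\ti\omega$. Put
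\[
W(z,\zeta)=\Psi(z+v,\zeta)+\Psi(z-v,\zeta)-2\Psi(z,\zeta).
\]
By Lemma \ref{hessian}, $|W|\leq C\e$. The vector $\sqrt\mu\,V$ has unit length for $G$, and the smallest eigenvalue of $\omega_t$ is at least $c\mu$. Therefore
\begin{align*}
\Delta W+2(n+1)\e&\geq\mu(z)\,|\p_\zeta+a(z)|^2_{\ti g(z+v)}\\
&\geq c\,\mu(z)\mu(z+v)\,|a(z)-a(z+v)|^2 .
\end{align*}
Let $\theta(t)\geq0$ be a cutoff that equals $1$ on $[0,T]$ and vanishes for $t\geq(1+T)/2$. Integrating \eqref{green} in $t$,
\[
\iint\chi\theta\,\Delta W\,dm_0\,dt=\iint W\Delta(\chi\theta)\,dm_0\,dt-\frac14\int_{t=0}(\chi V_1W-WV_1\chi)\,dm_0 .
\]
Proposition \ref{ricci} gives $|\Delta(\chi\theta)|\leq C_T$. At $t=0$ the field $a$ is bounded, and $W$ is a second difference of a fixed smooth function. So all terms on the right are $O(\e)$, except possibly $\int\chi\dot W\,dm_0$. But $\dot W$ is a second difference of the bounded function $\dot U_0$. Moving the difference onto $\chi\,dm_0$ shows that this term is $O(\e)$ too.
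\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to consider small $\e$.

\medskip\noindent{\bf Step 1.} The energy of $\mu$.

\medskip
Since $|\p\mu|_G^2\geq\mu|V\mu|^2$, inequality \eqref{chernlu} gives $\Delta\mu\geq|V\mu|^2-C\sigma\mu$. Let $N(t)=\int_X\mu\,dm_t=\int_X\mu^2dm_0$. By \eqref{green}, for $t\leq T':=(1+T)/2$,
\[
N''(t)\geq4\int_X|V\mu|^2dm_0-C_T=16\int_X|V\sqrt\mu|^2dm_t-C_T .
\]
Now $N(0)=1\leq N(t)\leq C$. Hence $N'(0)\geq0$ and $\int_0^{T'}(T'-t)N''dt\leq C$. We conclude that
\begin{equation}\label{muenergy}
\int_0^T\!\!\int_X|V\sqrt\mu|^2\,dm_t\,dt\leq C_T .
\end{equation}

\medskip\noindent{\bf Step 2.} The averaged density.

\medskip
Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/4]$, and supported in $[0,1)$. Put $k(x,x')=\chi_0(d_g(x,x')^2/\e)$ and
\[
\nu(x,t):=\e^{-n}\int_Xk(x,x')^2\,dm_t(x').
\]
Because the horizontal flows preserve $dm_t$,
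\[
V\nu=2\e^{-n}\int_Xk\,\big(a(x)\cdot\p_x+a(x')\cdot\p_{x'}\big)k\;dm_t(x').
\]
In a chart we have $\p_{x'}d_g^2=O(d_g)$ and $(\p_x+\p_{x'})d_g^2=O(d_g^2)$. So Cauchy--Schwarz gives
\[
\frac{|V\nu|^2}{\nu}\leq C\e^{-n}\int_{d_g(x,x')<\sqrt\e}\Big(\frac{|a(x)-a(x')|^2}{\e}+|a(x)|^2\Big)dm_t(x').
\]
Integrate against $dm_t(x)\,dt$. Using a partition of unity, Lemma \ref{twopoint} and $\mu|a|^2\leq\sigma$, we see that \eqref{muenergy} also holds for $\sqrt\nu$.

Clearly $\nu\geq c$ at $t=0$. Cover $X$ by at most $C\e^{-n}$ balls $B$ of radius $\sqrt\e/4$. On each of them $\nu\geq\e^{-n}m_t(B)$, so $\int_X\nu^{-1}dm_t\leq C$. Now define
\[
w:=(\mu^{-1}+\nu^{-1})^{-1/2}.
\]
Then $w^2\leq\min(\mu,\nu)$ and $|Vw|\leq|V\sqrt\mu|+|V\sqrt\nu|$. This proves (a).

\medskip\noindent{\bf Step 3.} The discs.

\medskip
Write $\e=\e_j$, let $B_j=B_g(x_j,2\sqrt\e)\times\{\zeta_j\}$, and put $\rho=\kappa t_0$. We have $|d\zeta|_G\leq C$, and Proposition \ref{ricci} applies for $t\leq T'$. So if $\kappa=\kappa(T)$ is small and $j$ is large, the $10\rho$-neighborhood of $B_j$ for $G$ is relatively compact in $X\times\{t_0/2<t<T'\}$. It also projects into a chart with coordinates $z$ centered at $x_0$. By \eqref{inverse} and Lemma \ref{hessian}, on this neighborhood
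\[
|d\zeta\wedge dz|_G^2\leq C\e\mu\,\tr_{\omega_t}\omega\leq C\e .
\]
Thus the metric $\rho^{-2}G$ and the functions $(\zeta-\zeta_j)/\rho$ and $z/\rho$ satisfy the hypotheses \eqref{hyp} of the appendix at every point of $B_j$. The constant $K$ there depends only on $T$.

Write $t=\mathrm{Re}\,\zeta_j$. Since $\nu(P_j)\geq\delta^2$, we have $m_t(B_g(x_j,\sqrt\e))\geq\delta^2\e^n$. Cover this ball by at most $C\rho^{-2n}$ balls of radius $c\rho\sqrt\e$ with centers in it. Because $\omega_t\leq C\omega$, we can choose $c$ so that each small ball has diameter less than $1$ for $\rho^{-2}G$. One of them has $m_t$-measure at least $c\delta^2(\rho^2\e)^n$. At least half of this measure lies in the subset $E_j$ where $\mu\geq c'\delta^2$, for a suitable $c'>0$.

On a fiber, the area measure of $\rho^{-2}G$ is a fixed multiple of $(\rho^2\e)^{-n}dm_t$. So both the area of $E_j$ and the function $|d\zeta|_G$ on $E_j$ are bounded below in terms of $\delta$ alone. Lemma \ref{applem}(i) now gives points $Q_j\in E_j$ whose unit balls are non-collapsed. It also gives a holomorphic map $f$ that approximates $z$ near $Q_j$. The radius of its domain in rescaled units, and the bound on $f'$, depend only on $T$ and $\delta$.

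Finally, join $Q_j$ to $P_j$ by a $g$-geodesic in $B_j$. Its length for $\rho^{-2}G$ is at most $C/\rho$, which is independent of $j$. By the Bishop--Gromov inequality, the unit balls along it are uniformly non-collapsed. As $\zeta=\zeta_j$ along this path, a bounded number of applications of Lemma \ref{applem}(ii) shows that the same $f$ approximates $z$ near $P_j$. Undoing the scaling, and shrinking the disc so that $f$ takes values in the chart, proves (b).
\end{proof}

We need one more estimate, to identify the boundary values of the discs.

\begin{lemma}\label{strong}
Let $a_0=-\frac12g^{k\ov l}h_{\ov l}\,\p_k$. Then $\int_X|a-a_0|_g\,dm_t\to0$ as $(\e,t)\to(0,0)$.
\end{lemma}

\begin{proof}
For a smooth $(1,0)$-form $\alpha$ on $X$, Stokes' theorem gives
\[
\int_X\alpha(a)\,\omega_t^n=-\frac n2\int_X\dot U_t\,\ii\,\ov\p\alpha\wedge\omega_t^{n-1}.
\]
By Proposition \ref{semiconcave}, the right side converges to $\int_X\alpha(a_0)\,\omega^n$. So $\mu a\to a_0$ weakly.

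Let $I(t)=\int_X\sigma\,dm_t$. By \eqref{chernlu}, $\Delta\sigma\geq-C\sigma^2$. Hence $0\leq I\leq C$ and $I''\geq-C$ on $[0,1/2]$, and so $I(t)\leq I(0)+Ct$ there. Since $\sigma\geq\mu|a|^2$,
\[
\int_X|\mu a|^2dm_0\leq I(0)+Ct\longrightarrow\int_X|a_0|^2dm_0 .
\]
Thus $\mu a\to a_0$ strongly in $L^2$. The lemma follows because $a_0$ is bounded and $\mu\to1$ in $L^1$.
\end{proof}

\section{Uniqueness and Branching of Geodesics}\label{ivp}

\begin{proof}[Proof of Theorem \ref{flow}]
Part (a) follows from Proposition \ref{semiconcave} and Theorem \ref{ambrosio}. Note that $\xi=\ii(a_0-\ov a_0)$. For the other parts, we lift a comb-shaped subset of $\Sigma$, starting from a random point, and let $\e\to0$.

\medskip\noindent{\bf Step 1.} The combs.

\medskip
Let $r_1$ be the constant in Theorem \ref{main}(b) for $T=1/2$ and $\delta=c_1$. Fix $q\in(0,1)$ with $q^2>1-r_1$. Put $\psi=\max(2c_1-w,0)$, which vanishes at $t=0$, and
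\[
\Lambda(t)=\frac1t\int_X\psi^2dm_t+t\int_X|Vw|^2dm_t .
\]
Hardy's inequality along the flow lines of $V_1$, together with Theorem \ref{main}(a), gives $\int_0^{1/2}\Lambda(t)\,dt/t\leq C$. So for all $k$ with $q^k\leq1/2$ we can choose $t_k^\e\in[q^{k+1},q^k]$ such that
\begin{equation}\label{sum}
\sum_k\Lambda(t_k^\e)\leq C .
\end{equation}

Choose $x\in X$ at random with law $dm_0$. The \emph{spine} is the flow line of $V_1$ starting at $(x,0)$. The $k$-th \emph{tooth} is the flow line of $V_2$, for $|y|\leq1$, through the point of the spine with $t=t_k^\e$. Let $Z^\e(t)$ and $Z_k^\e(y)$ be their projections to $X$. For each fixed $t$ and $y$, these have laws $dm_t$ and $dm_{t_k^\e}$ respectively.

Since $\int_X|a|^2dm_t\leq C_T$ for $t\leq T$, the curves have bounded expected energy on compact intervals. Hence the joint laws of $(Z^\e,(Z^\e_k)_k)$ on
\[
C([0,1),X)\times\prod_kC([-1,1],X)
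\]
are tight. Choose $\e_j\to0$ such that they converge weakly to a law $\mathbf P$, and such that $t_k^{\e_j}\to t_k$ for every $k$. Denote the limiting random curves by $Z$ and $Z_k$. Then $Z(t)$ has law $\omega_{u_t}^n/\int_X\omega^n$. By \eqref{pinch}, the law of $Z_k(y)$ is at most $(1+Ct_k)\,dm_0$.

\medskip\noindent{\bf Step 2.} Most combs stay where $w$ is bounded below.

\medskip
Fix $1/2\leq T<1$, $0<\delta<c_1$ and $0<\ell\leq1/4$. By Theorem \ref{main}(a) and Cauchy--Schwarz,
\[
\int_0^T\!\!\int_X|V_1\log w|\,dm_t\,dt\leq C_T .
\]
So the probability that $w<\delta$ somewhere on the part $t\leq T$ of the spine is at most $C_T/\log(2c_1/\delta)$.

On a tooth at height $t\leq\ell$ we have
\[
\sup_{|y|\leq\ell}\psi^2\leq\frac1{2\ell}\int_{-\ell}^\ell\psi^2dy+2\int_{-\ell}^\ell\psi\,|V_2\psi|\,dy .
\]
The expectation of the right side is at most $C\ell\Lambda(t)$. Also $\psi\geq c_1$ wherever $w\leq c_1$.

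Call a comb \emph{good} if $w\geq\delta$ on the spine for $t\leq T$, and $w\geq c_1$ for $|y|\leq\ell$ on every tooth with $q^k\leq\ell$. By \eqref{sum}, the probability of being good is at least
\begin{equation}\label{prob}
1-C\ell-C_T/\log(2c_1/\delta).
\end{equation}
Let $\mathcal K$ be the set of subsequential limits of good combs as $j\to\infty$. It is the decreasing intersection, over $J$, of the closures of the sets of good combs with $j\geq J$. By weak convergence, each of these closed sets has $\mathbf P$-measure at least \eqref{prob}. Hence so does $\mathcal K$.

\medskip\noindent{\bf Step 3.} Holomorphic extension.

\medskip
Fix an element of $\mathcal K$ and a sequence of good combs converging to it. Along the relevant parts of these combs, $|V|_G=\mu^{-1/2}\leq1/\delta$. So for a definite time they remain in the balls appearing in Theorem \ref{main}(b). That theorem therefore has three consequences:
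\begin{itemize}
\item $Z$ is real analytic on $(0,T)$.
\item For $q^k\leq\ell$ and $|y_0|<\ell$, there is a holomorphic map $f$ on the disc of radius $r_1t_k$ about $t_k+\ii y_0$, with $|f'|\leq1/r_1$, such that $f(t_k+\ii y)=Z_k(y)$ for $y$ near $y_0$.
\item When $y_0=0$, the same map satisfies $f(t)=Z(t)$ for $t$ near $t_k$.
\end{itemize}
By the identity theorem, the maps along the $k$-th tooth patch together to a holomorphic map on the rectangle
\[
R_k=\{|t-t_k|<r_1t_k,\ |y|<\ell\}.
\]
This map equals $Z$ on the real segment in $R_k$. If two of the rectangles meet, their intersection is a rectangle containing a real segment, so the two maps agree on it. Since $t_k\geq t_{k+1}>(1-r_1)t_k$, the $R_k$ cover $\{0<t<q^2\ell,\ |y|<\ell\}$.

We obtain a holomorphic map $F$ on this set, with $|F'|\leq1/r_1$ and $F(t)=Z(t)$. Being Lipschitz, $F$ extends continuously to $t=0$. Thus on $\mathcal K$ the curves $Z_k$ converge uniformly on $[-\ell,\ell]$ to $\gamma(y):=F(\ii y)$, and $\gamma(0)=Z(0)$.

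\medskip\noindent{\bf Step 4.} The boundary values.

\medskip
Let $\xi'$ be a continuous vector field on $X$, let $\chi\in C^\infty(X)$, and let $|y|\leq\ell$. The functional
\[
\mathcal R_{\xi'}(\gamma)=\Big|\chi(\gamma(y))-\chi(\gamma(0))-\int_0^y(\xi'\chi)(\gamma(s))\,ds\Big|
\]
is bounded and continuous on the space of curves. The curve $Z_k^\e$ has velocity $\ii(a-\ov a)$. So Lemma \ref{strong} shows that
\[
\limsup_{k\to\infty}\int\mathcal R_{\xi'}(Z_k)\,d\mathbf P\leq C_\chi\|\xi-\xi'\|_{L^1}.
\]
Let $\mathbf Q$ be the image of $\mathbf P|_{\mathcal K}$ under the map $\gamma=\lim_kZ_k$. Its marginals are at most $dm_0$, and $\int\mathcal R_{\xi'}\,d\mathbf Q\leq C_\chi\|\xi-\xi'\|_{L^1}$. The bound on the marginals allows us to let $\xi'\to\xi$ in $L^1$. Taking countably many $\chi$ and $y$, we find that $\mathbf Q$ is concentrated on integral curves of $\xi$. By Theorem \ref{ambrosio}, $F(\ii y)=\phi_y(Z(0))$ almost surely on $\mathcal K$.

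\medskip\noindent{\bf Step 5.} Conclusion.

\medskip
For each $T$, the quantity \eqref{prob} tends to $1$ as $\ell,\delta\to0$. Hence $\mathbf P$-almost surely, $Z$ is real analytic on $(0,1)$, and near $t=0$ it is the restriction of a map $F_x$ as in (b), with $x=Z(0)$. Since $Z(0)$ has law $dm_0$, this proves (b).

For a given $x$, the germ of $F_x$ is unique. Indeed, in a chart, the difference of two such maps is holomorphic and vanishes on a boundary interval, so it vanishes by Schwarz reflection. Therefore $Z(t)=\Phi_t(Z(0))$ for all $t<1$, almost surely. Restricting to a $\sigma$-compact set of full $\mathbf P$-measure shows that $\Phi_t$ is measurable. Taking laws gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
We may assume $T=1$ and $u_0=v_0=0$. The flow $\phi_y$, and hence the maps $\Phi_t$, depend only on $\omega$ and $h=\dot u_0=\dot v_0$, up to null sets. By Theorem \ref{flow}, $\omega_{u_t}^n=\omega_{v_t}^n$ for all $t<1$. Bounded solutions of the Monge--Amp\`ere equation are unique up to a constant \cite{Bl}, so $u_t-v_t$ is constant on $X$. Letting $\e\to0$ in \eqref{energy} gives $E(u_t)=t\int_Xh\,dm_0=E(v_t)$. So the constant is zero. The case $t=1$ follows by continuity.
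\end{proof}

As a first application, regularity of the initial data propagates for a short time.

\begin{corollary}
In the setting of Theorem \ref{flow}, suppose that $\omega_{u_0}$ and $\dot u_0$ are real analytic. Then for small $t$, the function $u-u_0$ is real analytic and $\omega_{u_t}>0$.
\end{corollary}

\begin{proof}
The Cauchy--Kovalevskaya theorem, applied to $\ddot v=|\p\dot v|^2_{\omega_v}$, gives a smooth geodesic with the same initial data on some interval $[0,T]$. By Lemma \ref{hessian}, $u_T\in C^{1,1}(X)$. So Theorem \ref{unique} applies.
\end{proof}

We finish with the example, which is based on Wolff's series \cite{Wo}. A function $\psi\in\PSH(X,\omega)$ with $\psi\leq0$ is a \emph{model potential} if every $\omega$-psh $\chi$ with $\chi\leq0$ and $\chi\leq\psi+O(1)$ satisfies $\chi\leq\psi$. A \emph{maximal test curve} is a family $\psi_\tau$ which is pointwise concave, decreasing and upper semicontinuous in $\tau$, vanishes for $\tau\ll0$, equals $-\infty$ for $\tau\gg0$, and consists of model potentials whenever it is not $-\infty$. The formula $u_t=\sup_\tau(\psi_\tau+t\tau)$ gives a bijection between maximal test curves and geodesic rays of bounded potentials starting at $0$ (\cite{RWN1,Da2}; see \cite[Section 4]{Da}).

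\begin{proof}[Proof of Theorem \ref{branch}]
Let $\omega=\ddbar\log(1+|z|^2)$ and $\eta(s)=-s\log s-(1-s)\log(1-s)$. For $0\leq s<1$ put
\[
g_s=\sup_{s\leq s'\leq1}\big(s'\log|z|^2+\eta(s')\big)-\log(1+|z|^2).
\]
This function is $\omega$-psh, and it is concave and decreasing in $s$. It vanishes outside the disc $\Omega_s=\{|z|^2<s/(1-s)\}$. Inside $\Omega_s$ it is negative, and the supremum is attained at $s'=s$. Define $\psi_\tau=0$ for $\tau\leq0$ and $\psi_\tau=-\infty$ for $\tau>2/3$. In between, put
\[
\psi_\tau=g_{s(\tau)},\qquad s(\tau)=\max(\tau,2\tau-\tfrac12).
\]

By Vitali's theorem, the disc $O=\{|z|<1/2\}$ is, up to a null set, a disjoint union of infinitely many discs with centers $z_k$ and radii $r_k$. Consider the subharmonic function
\[
L(z)=\sum_k4r_k^2\log|z-z_k|^2 .
\]
The mean value property shows that $L=\log|z|^2$ outside $O$. By the maximum principle, $L<0$ on $O$. For $1/2<\tau\leq2/3$ and $|z|<1$, define
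\[
\psi'_\tau=\tau\log|z|^2+(\tau-\tfrac12)L+\eta(2\tau-\tfrac12)-\log(1+|z|^2).
\]
This agrees with $\psi_\tau$ for $1/2\leq|z|<1$. In all other cases put $\psi'_\tau=\psi_\tau$. Then $\psi'_\tau$ is $\omega$-psh for $\tau\leq2/3$. On $O$, its left and right $\tau$-derivatives at $\tau=1/2$ are $\log|z|^2$ and $\log|z|^2+L$. Hence it is concave and decreasing in $\tau$.

Both $\psi_\tau$ and $\psi'_\tau$ are model potentials. To see this for $\psi'_\tau$, note that $\omega_{\psi'_\tau}$ is purely atomic on $\Omega_{s(\tau)}$. If $\chi\leq\psi'_\tau+O(1)$, then $\omega_\chi$ has atoms at least as large. So $\chi-\psi'_\tau$ agrees almost everywhere with a subharmonic function on $\Omega_{s(\tau)}$. If also $\chi\leq0$, the maximum principle gives $\chi\leq\psi'_\tau$. The same argument applies to $\psi_\tau$.

We thus have two distinct maximal test curves, and so two distinct rays $u_t$ and $v_t$. They agree outside $O$. For $z\in O$ and $t\leq\log4$ we have $\log|z|^2+t\leq0$. Both suprema can then be taken over $\tau\leq1/2$, where the test curves agree. Hence $u_t=v_t$ for $t\leq\log4$. Finally,
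\[
u_t+\log(1+|z|^2)=\sup_{0\leq s\leq1}\Big(s\log|z|^2+\eta(s)+t\min\{s,\tfrac s2+\tfrac14,\tfrac23\}\Big).
\]
The expression in parentheses is uniformly concave in $s$, so $u_t$ is locally $C^{1,1}$ on $\C^*$. It equals $\log(1+e^t|z|^2)-\log(1+|z|^2)$ near $0$ and $2t/3$ near $\infty$. Hence $u_t\in C^{1,1}(\mathbb P^1)$.
\end{proof}

For $1/2<\tau\leq2/3$, the potentials $\psi_\tau\neq\psi'_\tau$ have positive mass, and both have contact set $\mathbb P^1\setminus\Omega_{s(\tau)}$. This is the example promised in the introduction.

\appendix

\section{Holomorphic Functions and Bounded Ricci Curvature}

We consider pointed K\"ahler manifolds $(N_j,G_j,P_j)$ of complex dimension $n+1$. They carry holomorphic maps $\zeta_j:N_j\to\C$ and $z_j:N_j\to\C^n$, with $\zeta_j(P_j)=0$ and $z_j(P_j)$ bounded. We assume that $B_{10}(P_j)$ is relatively compact and that, on this ball,
\begin{equation}\label{hyp}
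|\Ric|\leq1,\qquad\mathrm{Lip}(\zeta_j),\ \mathrm{Lip}(z_j)\leq K,\qquad\sup|d\zeta_j\wedge dz_j|\to0 ,
\end{equation}
where $K\geq1$. The following structure theorem is due to Anderson \cite{An}, Cheeger--Colding \cite{CC2} and Cheeger--Colding--Tian \cite{CCT}; see also \cite{CN}.

\begin{theorem}\label{structure}
Suppose that $\vol\,B_1(P_j)\geq v>0$. Along a subsequence, the balls $\ov B_5(P_j)$ converge in the Gromov--Hausdorff sense, and the ball of radius $4$ in the limit is a disjoint union $\mathcal R\cup\mathcal S$ with the following properties.

The set $\mathcal R$ is open, and is a manifold with a $C^{1,\alpha}$ metric. On compact subsets of $\mathcal R$, the harmonic radii of the $G_j$ are bounded below and the convergence is $C^{1,\alpha}$. The set $\mathcal S$ has Hausdorff dimension at most $2n-2$. The intersection of $\mathcal R$ with any connected open set is connected and dense in that set.
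\end{theorem}

\begin{lemma}\label{applem}
Assume \eqref{hyp}.
\begin{enumerate}[(i)]
\item Let $E_j\subset B_1(P_j)\cap\{\zeta_j=0,\ |d\zeta_j|\geq\delta\}$ have $2n$-dimensional area at least $\delta$. Then there are $v,r\in(0,1)$, depending only on $n$, $K$ and $\delta$, for which the following holds. We have $\vol\,B_1(P_j)\geq v$. Along a subsequence, there are points $Q_j\in E_j$, a number $s>0$ and a holomorphic map $f:\{|\zeta|<r\}\to\C^n$ with $|f'|\leq1/r$, such that $z_j-f(\zeta_j)\to0$ uniformly on $B_s(Q_j)$.
\item Suppose that $\vol\,B_1(P_j)$ is bounded below, and that $f$ is holomorphic and Lipschitz on $\{|\zeta|<r\}$, with $r\leq1$. If $z_j-f(\zeta_j)\to0$ uniformly on $B_s(P_j)$ for some $s>0$, then the same holds on $B_{r/2K}(P_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the proof of (i), constants depend only on $n$, $K$ and $\delta$. We first claim that for $Q\in E_j$ and $s\leq1$,
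\begin{equation}\label{area}
\mathrm{area}(E_j\cap B_s(Q))\leq Cs^{-2}\vol\,B_s(Q)\leq Cs^{2n}.
\end{equation}
The function $\theta=\log(4Ks/|\zeta_j|)$ is nonnegative and superharmonic on $B_{4s}(Q)$. The Cheng--Yau gradient estimate \cite{CY} gives
\[
\delta\leq|d\zeta_j|(Q)\leq Cs^{-1}\sup_{B_s(Q)}|\zeta_j|,
\]
so $\inf_{B_s(Q)}\theta\leq C$. By the weak Harnack inequality \cite{SC}, the average of $\theta$ on $B_{2s}(Q)$ is at most $C$. There is a cutoff $\chi\geq0$, equal to $1$ on $B_s(Q)$ and supported in $B_{2s}(Q)$, with $|\Delta\chi|\leq Cs^{-2}$ \cite[Theorem 6.33]{CC1}. By the Poincar\'e--Lelong formula, the left side of \eqref{area} is at most $-C\int\theta\,\Delta\chi$. The claim now follows from the Bishop--Gromov inequality.

Cover $E_j$ by a bounded number of unit balls centered on it. Then \eqref{area} and volume doubling give $\vol\,B_1(P_j)\geq v$.

Next we show that $E_j$ contains a point $Q_j$ whose harmonic radius is at least some $s_0(n,K,\delta)>0$. If no such $s_0$ existed, there would be a sequence of examples in which the supremum of the harmonic radius over $E_j$ tends to $0$. By Theorem \ref{structure}, a Hausdorff limit of the sets $\ov E_j$ is a compact subset of $\mathcal S$. It can therefore be covered by finitely many balls, centered on it, whose radii $s_i$ have $\sum s_i^{2n}$ arbitrarily small. For large $j$, the set $E_j$ is covered by corresponding balls of radii $2s_i$ centered on $E_j$. By \eqref{area}, this contradicts $\mathrm{area}(E_j)\geq\delta$.

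In harmonic coordinates about $Q_j$, on a ball of definite size, the metrics are bounded in $C^{1,\alpha}$. Hence the harmonic functions $\zeta_j$ and $z_j$ are bounded in $C^{2,\alpha}$. Along a subsequence they converge in $C^2$ to functions $\zeta$ and $z$ with $d\zeta\wedge dz=0$.

The differential of a holomorphic function is a conformal submersion onto $\C$ wherever it is nonzero, and $|d\zeta_j|(Q_j)\geq\delta$. So by the implicit function theorem, the center has a neighborhood of the form $\{|\zeta|<r\}\times B^{2n}$, with $r$ of definite size. On it, $\zeta$ is the first projection and $|d\zeta|\geq\delta/2$. There $dz=\lambda\,d\zeta$ with $|\lambda|\leq C$. Hence $z=f(\zeta)$, where $f$ is holomorphic and $|f'|\leq C$. After decreasing $r$, this proves (i).

For (ii), the functions $z_j-f(\zeta_j)$ are harmonic and uniformly Lipschitz on $B_{r/K}(P_j)$. Any subsequential limit is harmonic on the regular part of the limit ball, and vanishes on a nonempty open subset of it. This regular part is connected, and unique continuation holds for Lipschitz metrics \cite{AKS}. So the limit vanishes on the regular part, and by density it vanishes everywhere.
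\end{proof}

\end{document}
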